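\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Infinite geodesics in nilpotent Lie groups are asymptotically straight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every infinite geodesic in a simply connected nilpotent Lie group is calibrated, up to a bounded error, by a homomorphism to $\R$. For a sub-Riemannian distance, this says that its velocity differs from a constant by a square integrable function. In particular, an infinite geodesic in a Carnot group of any rank and step has exactly one blowdown, which is a line. Hakavuori and Le Donne proved that the horizontal projection of such a geodesic stays near a hyperplane, and raised the possibility that it is asymptotic to one. We prove this for each end in rank $2$ and disprove it in every higher rank.
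\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected nilpotent Lie group. Call a distance $d$ on $G$ {\it admissible} if it is left-invariant, induces the manifold topology, and has compact closed balls. Left-invariant Riemannian, sub-Riemannian and sub-Finsler distances are admissible. Throughout, $I$ stands for $[0,\infty)$ or $\R$. A map $\gamma:I\to G$ is an {\it infinite geodesic} if it is an isometric embedding, and a {\it rough geodesic} if
\begin{align*}
\sup_{s,t\in I}\big|\,d(\gamma(s),\gamma(t))-|s-t|\,\big|<\infty.
\end{align*}

Our main result is the following.

\begin{maintheorem}\label{t:main}
Let $d$ be an admissible distance on $G$ and let $\gamma:I\to G$ be a rough geodesic. Then there is a $1$-Lipschitz homomorphism $\ell:G\to\R$ such that
\begin{align*}
\sup_{t\in I}|\ell(\gamma(t))-t|<\infty.
\end{align*}
\end{maintheorem}

Conversely, a map that admits such an $\ell$ and satisfies $d(\gamma(s),\gamma(t))\leq|s-t|+C$ is plainly a rough geodesic. So the commutator subgroup accounts for only a bounded amount of the length of an infinite geodesic.

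In the sub-Riemannian case the conclusion becomes a square integrability statement. We write $\pi:G\to G/[G,G]$ for the projection. In a Carnot group we identify $G/[G,G]$ with the horizontal layer, and $\delta_\lambda$ denotes the dilations. A {\it blowdown} of $\gamma$ is a locally uniform limit of $t\mapsto\delta_{1/\lambda}(\gamma(\lambda t))$ along a sequence $\lambda\to\infty$.

\begin{maintheorem}\label{t:L2}
Let $d$ be a left-invariant sub-Riemannian distance on $G$ and let $\gamma:I\to G$ be an infinite geodesic with left-trivialized velocity $u$. Then there is a horizontal unit vector $v$ such that
\begin{align}\label{e:L2}
\int_I|u(t)-v|^2\,dt<\infty.
\end{align}
If $G$ is a Carnot group, then $\pi(\gamma(t))=tv+o(|t|^{1/2})$, and $t\mapsto\exp(tv)$ is the only blowdown of $\gamma$. A rough geodesic in a sub-Riemannian Carnot group also has exactly one blowdown, which is a horizontal line.
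\end{maintheorem}

In sub-Riemannian Carnot groups of step $2$ every infinite geodesic is a line \cite{Hak}. This fails in the Engel group \cite{AS} and in jet spaces \cite{BM}. To our knowledge, the strongest earlier results for general Carnot groups are those of Hakavuori and Le Donne \cite{HL23}. For an infinite geodesic $\gamma:\R\to G$ in rank at least $2$, they proved that $\pi\circ\gamma$ stays within a bounded distance of a hyperplane. They also showed that the blowdowns lie in a proper Carnot subgroup, that at least one of them is a line, and that each is a line or is abnormal. This identifies the blowdowns in rank $2$. In higher rank it leaves open whether they are all lines and whether they are unique, and it does not give \eqref{e:L2} even in rank $2$. Theorem \ref{t:L2} settles these points.

In the introduction of \cite{HL23} it is suggested that the projection might actually be asymptotic to the hyperplane. This should be read one end at a time, since the two ends of a geodesic in a jet space can approach different parallel lines \cite{BM}. Our last theorem decides the question in every rank. It also shows that the exponent $1/2$ in Theorem \ref{t:L2} cannot be lowered.

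\begin{maintheorem}\label{t:asymptote}
The following hold for sub-Riemannian Carnot groups.
\begin{enumerate}[(a)]
\item If $G$ has rank $2$ and $\gamma:[0,\infty)\to G$ is an infinite geodesic, then there is an affine line $L$ with $\dist(\pi(\gamma(t)),L)\to0$ as $t\to\infty$.
\item For every $r\geq3$ there are a group $G$ of rank $r$ and an infinite geodesic $\gamma:\R\to G$ such that no nonzero linear functional of $\pi(\gamma(t))$ has a finite limit as $t\to+\infty$. Thus $\pi\circ\gamma$ is asymptotic to no affine hyperplane.
\item For every $\alpha<1/2$ there are a group $G$ of rank $3$ and an infinite geodesic $\gamma:\R\to G$ such that $t^{-\alpha}\dist(\pi(\gamma(t)),L)\to\infty$ as $t\to+\infty$, for every affine line $L$.
\end{enumerate}
\end{maintheorem}

These results may be compared with what is known at small scales. Sub-Riemannian geodesics have no corners \cite{HL16} and have at least one straight tangent at each point \cite{MPV}. However, they need not be smooth \cite{CJM}, even at interior points in Carnot groups \cite{RSS,CLN}. Tangents of geodesics are infinite geodesics, so Theorem \ref{t:L2} applies to all of them. A corner violates \eqref{e:L2}, so the theorem contains the non-minimality of corners in Carnot groups.

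The plan of the proof has a parallel in the work of Li and Schul \cite{LS} on the traveling salesman problem in the Heisenberg group. There, the excess in the triangle inequality at one ball cannot always be controlled by the flatness of that ball. Li and Schul charge it instead to a ``future ball'', which they locate by a bounded number of searches. Each search rests on an area computation: a sideways offset of size $M$, kept up over a horizontal distance $L$, produces a vertical displacement of order $ML$.

We too decline to pay for a defect where it occurs. A shortcut in an infinite geodesic displaces the rest of the curve by an element of $G$, possibly a huge one. We cancel this element in {\it future windows}, which are intervals of time far from the shortcut. One search is made for each term of the lower central series. A similar area computation is used in reverse: if the window is wide enough, a tiny sideways offset produces any prescribed displacement in the next layer. The number of searches does not depend on the size of the shortcut, and this is the source of the bounded error in Theorem \ref{t:main}.

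Correcting endpoints by such offsets is due to Leonardi and Monti \cite{LM}. It was used at large scales in \cite{HL23}, for curves that leave every neighborhood of every hyperplane. The difficulty is that a geodesic does stay near a hyperplane, so that wide windows do not exist in $G$. We add time as a coordinate and pass to a subgroup $H\leq G\times\R$ of least dimension near which the graph of $\gamma$ stays. This subgroup need not be normal or dilation invariant, but in it wide windows always exist. Displacements in $H/[H,H]$ cannot be produced by offsets. For these we delete or repeat a bounded number of arcs, using the halving argument of Burago \cite{Bur} and Stromquist and Woodall \cite{SW}. For abelian covers of compact manifolds, an analogue of Theorem \ref{t:main} goes back to Bangert \cite{Ban}.

The subgroup $H$ need not be rational with respect to a given lattice. For this reason our proof does not answer the question {\it Does Theorem \ref{t:main} hold for word metrics on finitely generated nilpotent groups?}

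Section 2 fixes notation. Section 3 contains the lemmas on windows, and Section 4 combines them into the main proposition. Theorems \ref{t:main}, \ref{t:L2} and \ref{t:asymptote}(a) are proved in Section 5, and the examples are constructed in Section 6.

\section{Preliminaries}

Let $H$ be a simply connected nilpotent Lie group with Lie algebra $\h$. The exponential map is a diffeomorphism. The connected Lie subgroups of $H$ are the exponentials of subalgebras, and they are closed and simply connected. We write $H_1=H$ and $H_{j+1}=[H,H_j]$, and $\h_j$ for the Lie algebra of $H_j$. Then $[\h_i,\h_j]\subseteq\h_{i+j}$, and $H_j/H_{j+1}$ is central in $H/H_{j+1}$. For $g\in H$ we let $\bar g\in\h/\h_2$ be the class of $\log g$. The map $g\mapsto\bar g$ is a homomorphism with kernel $H_2$. See \cite{CG} for these facts.

Given an admissible distance on $G$, we put $|g|=d(1,g)$. The next lemma is well known (compare \cite{Pan}). We include the proof because $d$ is not assumed to be a length metric.

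\begin{lemma}\label{l:stable}
There is a seminorm $\|\cdot\|$ on $G/[G,G]$ such that
\begin{align*}
\lim_{k\to\infty}\frac{|g^k|}{k}=\|\pi(g)\|\leq|g|,\qquad\forall g\in G.
\end{align*}
\end{lemma}

\begin{proof}
We prove this, by induction on the step, for any function $|\cdot|:G\to[0,\infty)$ that is symmetric, subadditive, and bounded on compact sets. By subadditivity the limit $N(g)$ exists and $N(g)\leq|g|$. Moreover $N(g^k)=|k|N(g)$, and $N$ is subadditive on commuting elements. If $G$ is abelian, then $N$ is subadditive, homogeneous over $\mathbb{Q}$ and locally bounded, so it is a seminorm.

Otherwise let $Z=G_j$, $j\geq2$, be the last nontrivial term of the lower central series. For $p\in G$ and $q\in G_{j-1}$ the commutator $[p,q]$ is central, so $[p,q]^{k^2}=[p^k,q^k]$ has size $O(k)$. Hence $N$ vanishes on these commutators, and therefore on $Z$. The function $|gZ|=\inf_{z\in Z}|gz|$ on $G/Z$ has the three properties above. Its limit $N'$ satisfies $N'(gZ)\leq N(g)$. On the other hand, for $z\in Z$,
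\begin{align*}
kN(g)=N(g^k)\leq N(g^kz)+N(z^{-1})\leq|g^kz|.
\end{align*}
Taking the infimum over $z$ and letting $k\to\infty$ gives $N(g)\leq N'(gZ)$. The inductive hypothesis for $G/Z$ finishes the proof.
\end{proof}

A left-invariant sub-Riemannian distance is given by a subspace $\Delta\subseteq\g$ that generates $\g$, together with an inner product on $\Delta$. A curve is horizontal if it is absolutely continuous and its left-trivialized velocity $u$ lies in $\Delta$ almost everywhere. Its length is $\int|u|$, and $d$ is the infimum of lengths. An infinite geodesic is horizontal with $|u|=1$. If a sequence of velocities converges in $L^2$ on a compact interval, then the corresponding curves issuing from $1$ converge uniformly.

A Carnot group has a grading $\g=V_1\oplus\dots\oplus V_s$ generated by $\Delta=V_1$. Its rank is $\dim V_1$ and its step is $s$. The dilation $\delta_\lambda$ acts on $V_j$ by $\lambda^j$ and multiplies distances by $\lambda$. A Lipschitz path in $V_1$ has a unique horizontal lift through any point above its initial point, and the lift has the same length.

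In the free Carnot group of rank $r$ and step $s$, the endpoints of a horizontal curve determine the iterated integrals of order at most $s$ of its projection to $\R^r$ \cite{Chen}. Consequently, if two horizontal curves have the same endpoints, then every $1$-form on $\R^r$ with polynomial coefficients of degree less than $s$ has the same integral over their projections.

\section{Lemmas: Future windows}

In this section and the next, $H$ is a simply connected nilpotent Lie group and $n=\dim\h/\h_2$. We fix a Euclidean norm on $\h/\h_2$. We say that a continuous curve $h:I\to H$ is {\it spread} if every nonzero linear functional on $\h/\h_2$ is unbounded on $\{\overline{h(t)}:t\in I\}$. A {\it window} is a compact interval $K=[s,t]\subseteq I$, and its {\it increment} is
\begin{align*}
a(K)=\overline{h(t)}-\overline{h(s)}.
\end{align*}
Windows are {\it non-overlapping} if their interiors are disjoint.

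The first lemma says that any curve with bounded jumps is spread, once it is moved a bounded amount and viewed in the right subgroup.

\begin{lemma}\label{l:subgroup}
Let $N$ be a simply connected nilpotent Lie group. Let $c:I\to N$ be a map such that $\{c(s)^{-1}c(t):|s-t|\leq1\}$ is relatively compact. Then there are a connected Lie subgroup $H\leq N$ and a spread curve $h:I\to H$ such that $\{h(t)^{-1}c(t):t\in I\}$ is relatively compact.
\end{lemma}

\begin{proof}
Consider the connected Lie subgroups $H$ for which $c(I)\subseteq HQ$ for some compact set $Q$. The group $N$ is one of them. Take one of least dimension. For each integer $j\in I$ choose $h(j)\in H$ with $h(j)^{-1}c(j)\in Q$. The elements $h(j)^{-1}h(j+1)$ lie in a compact subset of $H$. Set
\begin{align*}
h(j+\theta)=h(j)\exp\big(\theta\log(h(j)^{-1}h(j+1))\big),\qquad0\leq\theta\leq1.
\end{align*}
Then $h$ is continuous and $h(t)^{-1}c(t)$ stays in a compact set $Q'$.

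Suppose that $|\lambda(\overline{h(t)})|\leq C$ for some nonzero functional $\lambda$. Let $H'=\{g\in H:\lambda(\bar g)=0\}$, a connected subgroup of codimension one. Pick $W\in\h$ with $\lambda(\overline{\exp W})=1$. Then $c(I)\subseteq H'\exp([-C,C]W)\,Q'$, which contradicts the choice of $H$.
\end{proof}

The next lemma is the search for windows. It is a variant of the search for configurations of large size in \cite{HL23}. When $I=[0,\infty)$, the interval $J$ below is always assumed to begin at $0$, and ``outside $J$'' means to the right of $J$.

\begin{lemma}\label{l:windows}
Let $h$ be spread, let $J=[T_-,T_+]\subset I$, and let $\eta>0$. Then there are non-overlapping windows $K_1,\dots,K_n$, each contained in $(-\infty,T_-]$ or in $[T_+,\infty)$, such that every $b\in\h/\h_2$ can be written as
\begin{align*}
b=\sum_{k=1}^n\mu_k\,a(K_k),\qquad|\mu_k|\leq\eta|b|.
\end{align*}
\end{lemma}

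\begin{proof}
Let $E$ be the set of increments of the windows $[T_+,t]$ and, if $I=\R$, of the windows $[t,T_-]$. Since $h$ is spread and $h(J)$ is compact, no nonzero functional is bounded on $E$. So the convex hull of $E\cup(-E)$ is the whole space. Hence there is a finite set $E_0\subset E$ such that the convex hull of $E_0\cup(-E_0)$ contains the ball of radius $n/\eta$.

Choose $b_1,\dots,b_n\in E_0$ to maximize $|\det(b_1,\dots,b_n)|$. By Cramer's rule, the coordinates of any element of $E_0$ in this basis have absolute value at most $1$. So those of an arbitrary $b$ have absolute value at most $\eta|b|/n$. The $n$ times that define the $b_i$, together with $T_\pm$, cut out $n$ non-overlapping windows outside $J$. Each $b_i$ is the sum of the increments of some of these windows, and the lemma follows.
\end{proof}

We will need to use a prescribed fraction of a window while cutting it only a bounded number of times. The following argument is that of \cite{SW} and \cite{Bur}.

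\begin{lemma}\label{l:fraction}
Let $h$ be continuous, let $K$ be a window, and let $\mu\in[0,1]$. Then $K$ contains at most $n+3$ non-overlapping windows whose increments add up to $\mu\,a(K)$.
\end{lemma}

\begin{proof}
Let $\mathcal F_m$ be the set of $\mu\in[0,1]$ for which this can be done with at most $m$ windows. It contains $0$, and it is closed by compactness. Passing to the complement in $K$ shows that $\mu\in\mathcal F_m$ implies $1-\mu\in\mathcal F_{m+1}$.

We claim that $\mu\in\mathcal F_m$ implies $\mu/2\in\mathcal F_{\lfloor(m+n)/2\rfloor}$. Translate the $m$ arcs of $\bar h$ and join them end to end, to get a continuous path $[0,1]\to\h/\h_2$. For $\omega$ in the sphere $S^n\subset\R^{n+1}$, divide $[0,1]$ into consecutive intervals of lengths $\omega_0^2,\dots,\omega_n^2$. Add up the increments of the path over these intervals, with the signs of $\omega_0,\dots,\omega_n$. This defines a continuous odd map $S^n\to\h/\h_2$, which has a zero by the Borsuk--Ulam theorem. Thus $n$ cuts divide our windows into at most $m+n$ pieces, forming two families with equal total increment. The smaller family proves the claim.

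It follows that $\mathcal F_{n+3}$ is stable under $\mu\mapsto\mu/2$ and under $\mu\mapsto1-(1-\mu)/2=(1+\mu)/2$. So it contains every dyadic rational in $[0,1)$, and hence all of $[0,1]$.
\end{proof}

The last lemma is the area computation. In the Heisenberg group it says that sliding an arc sideways by $Y$ changes the height of the endpoint by the area of the parallelogram spanned by $Y$ and the chord of the arc. The bracket below is well defined modulo $\h_{j+1}$ because $[\h_2,\h_{j-1}]\subseteq\h_{j+1}$.

\begin{lemma}\label{l:area}
Let $j\geq2$, $Y\in\h_{j-1}$ and $p,q\in H$. Then $w=p\exp(-Y)p^{-1}\cdot q\exp(Y)q^{-1}$ lies in $H_j$, and
\begin{align*}
\log w\equiv[\bar q-\bar p,Y]\pmod{\h_{j+1}}.
\end{align*}
\end{lemma}

\begin{proof}
We have $w=\exp(-\Ad_pY)\exp(\Ad_qY)$. Modulo $\h_{j+1}$, we have $\Ad_pY\equiv Y+[\bar p,Y]$ and $\Ad_qY\equiv Y+[\bar q,Y]$. Both vectors lie in $Y+\h_j$, so their bracket lies in $\h_{j+1}$. Now apply the Baker--Campbell--Hausdorff formula.
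\end{proof}

\section{Main proposition}

Fix a continuous curve $h:I\to H$. A {\it move} consists of a window $[s,t]$, called its support, and an element $e\in H$, called its error. It replaces the passage $h(s)^{-1}h(t)$ by $h(s)^{-1}e\,h(t)$, so that the rest of the curve is translated on the left by $e$. We allow three kinds of moves.
\begin{itemize}
\item A {\it deletion} has $e=h(s)h(t)^{-1}$. The new passage is $1$, and $\bar e=-a([s,t])$.
\item A {\it repetition} has $e=h(t)h(s)^{-1}$. The new passage is $(h(s)^{-1}h(t))^2$, and $\bar e=a([s,t])$.
\item An {\it insertion} of $z\in H$ has $s=t$ and $e=h(s)zh(s)^{-1}$. The new passage is $z$.
\end{itemize}
A list of moves with supports $[s_i,t_i]$ is {\it ordered} if $t_i\leq s_{i+1}$ for all $i$.

\begin{proposition}\label{p:future}
There is a number $m$, depending only on $H$, with the following property. Let $h:I\to H$ be spread, let $J\subset I$ be a compact interval, let $g\in H$, and let $U$ be a neighborhood of $1$ in $H$. Then there is an ordered list of at most $m$ moves, with errors $e_1,\dots,e_q$, such that:
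\begin{enumerate}[(i)]
\item for some $p$, the first $p$ moves are supported to the left of $J$ and the others to the right of $J$, endpoints being allowed;
\item all inserted elements belong to $U$;
\item $e_1\cdots e_p\;g\;e_{p+1}\cdots e_q=1$.
\end{enumerate}
If $I=[0,\infty)$, then $p=0$. If $g\in H_2$, then all the moves can be taken to be insertions.
\end{proposition}

\begin{proof}
We build the list in stages. At stage $j$ we have an ordered list satisfying (i) and (ii) for which the product $g_j$ on the left hand side of (iii) lies in $H_j$. Let $J_j$ be the smallest interval containing $J$ and all the supports used so far. New moves will be supported outside $J_j$, so they multiply $g_j$ on the left and on the right. We begin at stage $1$ with the empty list, or at stage $2$ with the empty list if $g\in H_2$.

{\bf From stage $1$ to stage $2$.} By Lemma \ref{l:windows}, there are non-overlapping windows $K_1,\dots,K_n$ outside $J$ with
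\begin{align*}
-\bar g=\sum_{k=1}^n\mu_k\,a(K_k),\qquad|\mu_k|\leq1.
\end{align*}
By Lemma \ref{l:fraction}, each $K_k$ contains at most $n+3$ non-overlapping windows with total increment $|\mu_k|\,a(K_k)$. We repeat these if $\mu_k>0$ and delete them if $\mu_k<0$. The classes of the errors add up to $-\bar g$, so $g_2\in H_2$. We have used at most $n(n+3)$ moves.

{\bf From stage $j\geq2$ to stage $j+1$.} Fix a basis $b_1,\dots,b_n$ of $\h/\h_2$ consisting of unit vectors. Since $\h_j=[\h,\h_{j-1}]$, there are $Z_1,\dots,Z_n\in\h_{j-1}$ with
\begin{align*}
-\log g_j\equiv\sum_{i=1}^n[b_i,Z_i]\pmod{\h_{j+1}}.
\end{align*}
Only now do we choose the windows. Given $\eta>0$, Lemma \ref{l:windows} provides non-overlapping windows $K_k=[s_k,t_k]$ outside $J_j$ such that $b_i=\sum_k\mu_{ik}\,a(K_k)$ with $|\mu_{ik}|\leq\eta$. Put $Y_k=\sum_i\mu_{ik}Z_i$. Then
\begin{align}\label{e:solve}
-\log g_j\equiv\sum_{k=1}^n[a(K_k),Y_k]\pmod{\h_{j+1}}.
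\end{align}
The $Z_i$ do not depend on $\eta$, so we may take $\eta$ so small that $\exp(\pm Y_k)\in U$ for all $k$.

For each $k$, insert $\exp(-Y_k)$ at $s_k$ and $\exp(Y_k)$ at $t_k$. Since the windows do not overlap, these two moves can be placed next to each other in the ordered list. By Lemma \ref{l:area}, the product of their errors lies in $H_j$ and has logarithm $[a(K_k),Y_k]$ modulo $\h_{j+1}$. As $H_j/H_{j+1}$ is central in $H/H_{j+1}$, equation \eqref{e:solve} gives $g_{j+1}\in H_{j+1}$. We have used $2n$ further moves.

If $H$ has step $s$, then $g_{s+1}=1$. So we may take $m=n(n+3)+2n(s-1)$.
\end{proof}

\section{The excess of an infinite geodesic}

\begin{proof}[Proof of Theorem \ref{t:main}]
On $G\times\R$ define
\begin{align*}
\phi(g,\tau)=|g|-\tau.
\end{align*}
This function is continuous and subadditive, and it vanishes at the identity. Let $c(t)=(\gamma(t),t)$. To say that $\gamma$ is a rough geodesic is to say that $\phi(c(s)^{-1}c(t))$ is bounded over all $s\leq t$. Closed balls are compact, so Lemma \ref{l:subgroup} applies to $c$. It gives a connected subgroup $H\leq G\times\R$ and a spread curve $h:I\to H$ with $h(t)^{-1}c(t)$ in a compact set. By subadditivity there is $C_1>0$ such that
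\begin{align}\label{e:passage}
|\phi(h(s)^{-1}h(t))|\leq C_1,\qquad\forall s\leq t.
\end{align}

Let $w\in H$. Apply Proposition \ref{p:future} with
\begin{align*}
J=\{0\},\qquad g=h(0)\,w\,h(0)^{-1},\qquad U=\{z\in H:\phi(z)<C_1\}.
\end{align*}
Regard $g$ as the error of an insertion of $w$ at time $0$, and put it in its place in the list. We obtain an ordered list of $k\leq m+1$ moves, with supports $[s_i,t_i]$ and errors $e_i$, such that $e_1\cdots e_k=1$. Therefore
\begin{align*}
h(s_1)^{-1}h(t_k)=\big(h(s_1)^{-1}e_1h(t_1)\big)\big(h(t_1)^{-1}h(s_2)\big)\big(h(s_2)^{-1}e_2h(t_2)\big)\cdots\big(h(s_k)^{-1}e_kh(t_k)\big).
\end{align*}
One factor on the right is $w$. By \eqref{e:passage} and the choice of $U$, each of the other new passages has $\phi\leq2C_1$, and each of the at most $m$ factors $h(t_i)^{-1}h(s_{i+1})$ has $\phi\leq C_1$. The left hand side has $\phi\geq-C_1$. Hence
\begin{align}\label{e:lower}
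\phi(w)\geq-(3m+1)C_1,\qquad\forall w\in H.
\end{align}

The right hand side of \eqref{e:lower} does not depend on $w$. So we may apply it to the powers $w^k$ and $w^{-k}$ of $w=(g,\tau)$, divide by $k$, and use Lemma \ref{l:stable}. This gives
\begin{align*}
|\tau|\leq\|\pi(g)\|,\qquad\forall(g,\tau)\in H.
\end{align*}
The image of $H$ under $(g,\tau)\mapsto(\pi(g),\tau)$ is a linear subspace of $G/[G,G]\times\R$. By the last inequality, it is the graph of a linear functional, defined on a subspace of $G/[G,G]$ and dominated by $\|\cdot\|$. Extend this functional by the Hahn--Banach theorem, and let $\ell$ be its composition with $\pi$. Then $|\ell(g)|\leq\|\pi(g)\|\leq|g|$, so $\ell$ is $1$-Lipschitz. The continuous homomorphism $(g,\tau)\mapsto\ell(g)-\tau$ vanishes on $H$. It is therefore bounded along $c$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:L2}]
Let $\ell$ be given by Theorem \ref{t:main}. Its differential restricted to $\Delta$ has the form $\langle v,\cdot\rangle$ with $v\in\Delta$, and $|v|\leq1$ because $\ell$ is $1$-Lipschitz. If $\gamma$ is an infinite geodesic, then
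\begin{align*}
\int_s^t\big(1-\langle v,u\rangle\big)=(t-s)-\big(\ell(\gamma(t))-\ell(\gamma(s))\big)
\end{align*}
is bounded over all $s\leq t$. The integrand is at least $1-|v|$, so $|v|=1$. It then equals $\frac12|u-v|^2$, which proves \eqref{e:L2}.

Now let $G$ be a Carnot group. Then $\pi(\gamma(t))-\pi(\gamma(0))-tv=\int_0^t(u-v)$. This is $o(|t|^{1/2})$ by the Cauchy--Schwarz inequality, applied outside a large compact interval.

Finally, let $\gamma$ be any rough geodesic, with $\ell$ and $v$ as above. The maps $t\mapsto\delta_{1/\lambda}(\gamma(\lambda t))$ are rough geodesics with additive error $O(1/\lambda)$, and their values at $0$ tend to $1$. By the Arzel\`a--Ascoli argument, every sequence $\lambda\to\infty$ has a subsequence along which they converge locally uniformly to an infinite geodesic $\sigma$ with $\sigma(0)=1$. Since $\ell\circ\delta_\lambda=\lambda\ell$, we get $\ell(\sigma(t))=t$. So the velocity of $\sigma$ is a unit vector whose inner product with $v$ is $1$. Hence $\sigma(t)=\exp(tv)$.
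\end{proof}

\begin{remark}
If $d$ is Riemannian, then $u$ solves the Euler--Arnold equation, which is quadratic, so $u$ is Lipschitz. Thus \eqref{e:L2} implies $u(t)\to v$ as $|t|\to\infty$. Also $v\perp[\g,\g]$, because $\langle v,\cdot\rangle$ is the differential of a homomorphism.
\end{remark}

For the next proof a bounded loss is not acceptable. We use instead the fact that insertions cost as little as we like.

\begin{proof}[Proof of Theorem \ref{t:asymptote}(a)]
We may assume $\gamma(0)=1$. Let $X=v$ be given by Theorem \ref{t:L2}, and complete it to an orthonormal basis $X,Y$ of $V_1$. Let $x,y:G\to\R$ be the corresponding coordinates of $\pi$. We must show that $y(\gamma(t))$ has a finite limit. Suppose that it does not. By \eqref{e:L2}, for each $\rho\geq0$,
\begin{align}\label{e:straight}
\gamma(t)^{-1}\gamma(t+\rho)\to\exp(\rho X)\qquad\text{as }t\to\infty.
\end{align}

For $g\in G$ and $T\leq T'$ put
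\begin{align*}
D(g;T,T')=d(\gamma(T),g\gamma(T'))-(T'-T)-x(g).
\end{align*}
The triangle inequality gives
\begin{align}\label{e:concat}
D(gg';T,T'')\leq D(g;T,T')+D(g';T',T'').
\end{align}
Call $g$ {\it free} if for all $T\geq0$ and $\eta>0$ there is $T'\geq T$ with $D(g;T,T')\leq\eta$. We make two observations.

First, suppose that $\gamma(T)=g\exp(Z)$ with $g$ free and $Z\in V_1$. Then
\begin{align*}
T'=d(1,\gamma(T'))\leq|Z|+d(\gamma(T),g\gamma(T'))=|Z|+T'-T+x(g)+D(g;T,T').
\end{align*}
Since $x(g)=x(\gamma(T))-\langle Z,X\rangle$, we conclude that
\begin{align}\label{e:excess}
T-x(\gamma(T))\leq|Z|-\langle Z,X\rangle.
\end{align}

Second, suppose that $\gamma(t)=h(t)k(t)$, where $h$ is a spread curve in a connected subgroup $H$ and $k(t)$ stays in a compact set. Then every $g\in[H,H]$ is free. Indeed, Proposition \ref{p:future} applied to $g^{-1}$ and $J=[0,T]$ gives times $T\leq t_1\leq\dots\leq t_q$, with $q\leq m$, and elements $z_i\in U$ such that
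\begin{align*}
g=\prod_{i=1}^qh(t_i)z_ih(t_i)^{-1}=\prod_{i=1}^q\gamma(t_i)z_i'\gamma(t_i)^{-1},\qquad z_i'=k(t_i)^{-1}z_ik(t_i).
\end{align*}
As $x(g)=0$, we have $D(g;T,t_q)\leq\sum_i|z_i'|$. This is at most $\eta$ if $U$ is small enough.

{\bf Case 1: $y\circ\gamma$ is unbounded.} Since $x(\gamma(t))=t+O(1)$ and $y(\gamma(t))=o(t)$, the curve $\gamma$ is spread in $G$. So every element of $[G,G]$ is free. Taking $Z=\pi(\gamma(T))$ in \eqref{e:excess} gives $|\pi(\gamma(T))|\geq T$ for all $T$. Thus $\pi\circ\gamma$ is a straight ray. Its direction must be $X$, so $y\circ\gamma=0$, a contradiction.

{\bf Case 2: $y\circ\gamma$ is bounded.} As it does not converge, there is an open interval $\Lambda$ each of whose values is taken at arbitrarily late times. Let $H=\ker y$, a normal subgroup, and write $\gamma(t)=h(t)k(t)$ with $k(t)=\exp(y(\gamma(t))Y)$. For $c\in\R$ let $W_c\in\h/\h_2$ be the class of $e^{c\ad Y}X$.

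The span of $Y$, $\h_2$ and the vectors $(\ad Y)^jX$, $j\geq0$, is a subalgebra containing $X$ and $Y$, so it is $\g$. Hence the vectors $(\ad Y)^jX$ span $\h/\h_2$. Since $W_c$ is a polynomial in $c$ with these vectors (divided by $j!$) as coefficients, the $W_c$ with $c\in\Lambda$ also span $\h/\h_2$.

Fix $c\in\Lambda$ and times $t_j\to\infty$ with $y(\gamma(t_j))=c$. By \eqref{e:straight},
\begin{align*}
h(t_j)^{-1}h(t_j+\rho)\to\exp(cY)\exp(\rho X)\exp(-cY),
\end{align*}
so $a([t_j,t_j+\rho])\to\rho W_c$. As $\rho$ and $c$ are arbitrary, $h$ is spread in $H$. Thus every element of $[H,H]$ is free.

Next, for $\tau\in\R$ let $g_j=\gamma(t_j)\exp(\tau X)\gamma(t_j)^{-1}\in H$. Then $\bar g_j=\tau W_c$ and $x(g_j)=\tau$. For fixed $T$ and large $j$,
\begin{align*}
D(g_j;T,t_j+|\tau|)\leq\big|\exp(\tau X)\gamma(t_j)^{-1}\gamma(t_j+|\tau|)\big|-|\tau|-\tau,
\end{align*}
and the right hand side tends to $0$ by \eqref{e:straight}.

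Now let $g\in H$, $T\geq0$ and $\eta>0$. Write $\bar g$ as a finite sum of vectors $\tau W_c$ with $c\in\Lambda$. Using the last paragraph once for each term, at later and later times, together with \eqref{e:concat}, we find $g'\in H$ and $T'$ with $\bar g'=\bar g$ and $D(g';T,T')\leq\eta/2$. Since $(g')^{-1}g\in[H,H]$ is free, another use of \eqref{e:concat} shows that $g$ is free.

We may therefore take $Z=LX+y(\gamma(T))Y$ in \eqref{e:excess}, for any $L>0$. Letting $L\to\infty$ gives $x(\gamma(T))\geq T$ for all $T$. So $u=X$ and $y\circ\gamma=0$, again a contradiction.
\end{proof}

\section{The examples and their length}

Both examples come from one construction. As in \cite{BM}, minimality is proved by a calibration. The calibration is valid only in a bounded range of one variable $\rho$, and we confine competitors to that range by an area estimate of the kind used in \cite{LiuS} and \cite{LS}.

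Write the points of $\R^r$ as $(x,y)$ with $y\in\R^{r-1}$. Let $\rho(y)$ be either $y_1$ or $(y_1^2+y_2^2)^{1/2}$. Let $f$ be a polynomial vector field on $\R^{r-1}$ such that
\begin{align*}
\langle f,\nabla\rho\rangle=0,\qquad|f|^2=P(\rho),
\end{align*}
where $P$ is a polynomial of degree $N$ with $P\geq0$ on $\R$, $P(0)=P(1)=0$, and $P>0$ on $(0,1)$. For small $\epsilon>0$ define functions of $\rho$ by
\begin{align*}
W=\epsilon^2P,\qquad F=1-\frac W2-\frac{W^2}4,\qquad R=\frac W2\Big(1-W-\frac{W^2}4\Big)^{1/2}.
\end{align*}
We use $R$ only where $W\leq1/4$, which includes $[0,1]$ when $\epsilon$ is small. Expanding the squares shows that
\begin{align}\label{e:unit}
F^2+W+R^2=1.
\end{align}

Let $\Gamma:\R\to\R^r$ be a solution of
\begin{align}\label{e:ode}
x'=F(\rho),\qquad y'=\epsilon f(y)+R(\rho)\nabla\rho,
\end{align}
with $\rho=1/2$ at time $0$. It has unit speed by \eqref{e:unit}. Along it $\rho'=R(\rho)$, so $\rho$ increases from $0$ to $1$ as $t$ runs over $\R$.

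\begin{lemma}\label{l:example}
If $\epsilon$ is small enough, then any horizontal lift of $\Gamma$ to the free Carnot group of rank $r$ and step $2N+1$ is an infinite geodesic.
\end{lemma}

\begin{proof}
Changing variables from $t$ to $\rho$ gives
\begin{align}\label{e:total}
\frac12\int_\R W\,dt\leq\int_\R(1-F)\,dt=\int_0^1\frac{1+W/2}{(1-W-W^2/4)^{1/2}}\,d\rho\leq2.
\end{align}
Fix $s<t$. Let $\sigma:[0,L]\to\R^r$ be the unit speed projection of a horizontal curve that has the same endpoints as the lift of $\Gamma|_{[s,t]}$, and suppose $L\leq t-s$. We must show that $L=t-s$. The forms $dx$, $P\,dx$, $F\,dx$ and $\langle f,dy\rangle$ have polynomial coefficients of degree at most $2N$. So each has the same integral over $\sigma$ as over $\Gamma|_{[s,t]}$. By \eqref{e:total}, along $\sigma$ we have
\begin{align}\label{e:competitor}
\int_0^L(1-x')\leq2,\qquad\int_0^LP(\rho)\,x'\leq4\epsilon^{-2}.
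\end{align}

We first bound $b=\max_\sigma|\rho|$. In this paragraph, constants depend only on $P$. Suppose that $b$ is larger than a suitable constant. The function $|\rho|$ is $1$-Lipschitz along $\sigma$ and is initially at most $1$. So $|\rho|\geq b/2$ for a time at least $b/2$, and during that time $P\geq cb^N$. Also $0\leq P\leq Cb^N$ along all of $\sigma$. Since $1-x'\geq0$, \eqref{e:competitor} gives
\begin{align*}
4\epsilon^{-2}\geq\int_0^LP-\int_0^LP\,(1-x')\geq\frac c2\,b^{N+1}-2Cb^N.
\end{align*}
Thus in all cases $b\leq C'\epsilon^{-2/(N+1)}$. It follows that $W\leq C''\epsilon^{2/(N+1)}$ wherever $|\rho|\leq\max(b,1)$. We take $\epsilon$ so small that this is at most $1/4$. The choice does not depend on $s$, $t$ or $\sigma$.

On the region $|\rho|\leq\max(b,1)$ put $S(y)=\int_0^{\rho(y)}R$. Since $R(0)=0$, this is a $C^1$ function, with gradient $R\nabla\rho$. The form
\begin{align*}
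\omega=F\,dx+\epsilon\langle f,dy\rangle+dS
\end{align*}
has norm $1$ by \eqref{e:unit}, and $\omega(\Gamma')=1$ by \eqref{e:ode}. It has the same integral over the two paths, so
\begin{align*}
L\geq\int_\sigma\omega=\int_{\Gamma|_{[s,t]}}\omega=t-s.
\end{align*}
\end{proof}

By \eqref{e:total}, the vector $v$ of Theorem \ref{t:L2} for this geodesic is the unit vector in the $x$ direction. In particular $x(t)=t+O(1)$ and $y(t)=o(t)$ along $\Gamma$.

\begin{proof}[Proof of Theorem \ref{t:asymptote}(b)]
Write $\zeta=y_1+iy_2=\rho e^{i\theta}$ and identify $\mathbb C$ with $\R^2$. Put
\begin{align*}
f_0=\begin{cases}
(i\zeta,\zeta^2,\dots,\zeta^k)&\text{if }r=2k+1,\\
(i\zeta,\zeta^2,\dots,\zeta^k,|\zeta|^2)&\text{if }r=2k+2,
\end{cases}
\qquad f=(1-|\zeta|^2)f_0.
\end{align*}
Then $f$ is orthogonal to $\nabla\rho$, and $|f|^2$ is an even polynomial in $\rho$ of the required kind. So Lemma \ref{l:example} applies.

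Along $\Gamma$ we have $\theta'=\epsilon(1-\rho^2)$, while $R$ vanishes to exactly second order at $\rho=1$. Hence $d\theta/d\rho$ is comparable to $(1-\rho)^{-1}$ near $\rho=1$. So $\theta\to\infty$ and $d\rho/d\theta\to0$ as $t\to+\infty$. Using $\theta$ as the parameter, \eqref{e:ode} gives
\begin{align*}
\frac{dy}{d\theta}=f_0(\zeta)+\frac{d\rho}{d\theta}\nabla\rho=f_0(e^{i\theta})+o(1).
\end{align*}

Suppose that $\beta_0x+\langle\beta,y\rangle$ has a finite limit as $t\to+\infty$. Then $\beta_0=0$, since $x(t)=t+O(1)$ and $y(t)=o(t)$. Moreover, the change in $\langle\beta,y\rangle$ over $[\theta_1+2\pi j,\theta_2+2\pi j]$ tends to zero as $j\to\infty$. So $\int_{\theta_1}^{\theta_2}\langle\beta,f_0(e^{i\theta})\rangle\,d\theta=0$ for all $\theta_1<\theta_2$. The real components of $f_0(e^{i\theta})$ are linearly independent trigonometric polynomials, so $\beta=0$.
\end{proof}

For $r=3$ the group has step $13$, and $y(t)$ spirals outward toward the unit circle, making infinitely many turns.

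\begin{proof}[Proof of Theorem \ref{t:asymptote}(c)]
Let $r=3$, $\rho=y_1$ and $f=(0,y_1^k(1-y_1)^k)$, where $k\geq2$. Lemma \ref{l:example} applies with $P=\rho^{2k}(1-\rho)^{2k}$. As $t\to+\infty$, the derivative $\rho'$ is comparable to $(1-\rho)^{2k}$, so $1-\rho$ is comparable to $t^{-1/(2k-1)}$. Then $y_2'=\epsilon\rho^k(1-\rho)^k$ is comparable to $t^{-k/(2k-1)}$, and $y_2$ is comparable to $t^{(k-1)/(2k-1)}$.

The distance from $\Gamma(t)$ to a line parallel to the $x$-axis is therefore comparable to $t^{(k-1)/(2k-1)}$, and its distance to any other line grows linearly. It remains to choose $k$ with $(k-1)/(2k-1)>\alpha$.
\end{proof}

\end{document}
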